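\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pp}{\mathfrak{p}}
\newcommand{\qq}{\mathfrak{q}}
\newcommand{\tm}{\mathsf{t}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\RD}{\operatorname{RapDec}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}
\title[The sharp range for homogeneous phase functions]{The sharp range of estimates for oscillatory integral operators with homogeneous phase functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

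\begin{abstract}
For every $n\geq 5$ we determine all exponents for which oscillatory integral operators with $1$-homogeneous phases obeying a convexity condition map $L^q$ to $L^p(\R^n)$ with a loss of $\lambda^\eps$. For $q=p$ and even $n$, this lowers Schippa's exponent $2\cdot\frac{3n}{3n-4}$ to the optimal value $2\cdot\frac{3n+2}{3n-2}$. The same argument proves the local smoothing conjecture for wave equations on compact Riemannian manifolds in the remaining case of even dimension $d\geq 4$. The new ingredient is a bound for the number of transverse crossings in an even-dimensional family of curved light rays.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the variable coefficient versions
\begin{equation*}
T^\lambda f(x)=\int_{\R^{n-1}} e^{i\phi^\lambda(x;\omega)}a^\lambda(x;\omega)f(\omega)\,d\omega,\qquad x\in\R^n,\quad\lambda\geq1,
\end{equation*}
of the extension operator for the cone. Here $\phi^\lambda(x;\omega)=\lambda\phi(x/\lambda;\omega)$ and $a^\lambda(x;\omega)=a(x/\lambda;\omega)$. The amplitude $a$ is smooth and compactly supported, with $1/2\leq|\omega|\leq2$ on its support. The phase $\phi$ is real, smooth for $\omega\neq0$, and $1$-homogeneous in $\omega$. Let $G$ be the unit vector in the direction of $\bigwedge_{j=1}^{n-1}\partial^2_{x\omega_j}\phi$. On $\supp a$ we require
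\begin{align*}
&C1)\quad \operatorname{rank}\partial^2_{x\omega}\phi=n-1,\\
&C2^+)\quad \partial^2_{\omega\omega}\langle\partial_x\phi,G(x;\omega_0)\rangle\big|_{\omega=\omega_0}\text{ is semidefinite of rank }n-2.
\end{align*}
We ask for which exponents every such operator satisfies
\begin{equation}\label{eq:Main}
\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{\eps,\phi,a}\lambda^\eps\|f\|_{L^q(\R^{n-1})}\qquad\text{for all }\eps>0.
\end{equation}

Lee \cite{Lee} extended Wolff's bilinear theorem \cite{Wolff} to variable coefficients, which settles the case $q=p$ for $n\leq4$. Schippa \cite{Schippa} combined the polynomial partitioning arguments of Ou--Wang \cite{OW} and Guth--Hickman--Iliopoulou \cite{GHI}. For $n\geq4$ he obtained \eqref{eq:Main} with $q=p\geq p_n$, where $p_n=2\cdot\frac{3n+1}{3n-3}$ for odd $n$ and $p_n=2\cdot\frac{3n}{3n-4}$ for even $n$. Recently X.~Wang \cite{WangOsc} proved \eqref{eq:Main}, without the factor $\lambda^\eps$, for $n\geq 4$, $p>2\cdot\frac{3n}{3n-4}$ and $\frac np\leq\frac{n-2}{q'}$. He also found new necessary conditions. A gap remained in every dimension $n\geq5$, and for even $n$ it remained on the diagonal $q=p$ as well. We close it. Let
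\begin{equation*}
p_n^*=\begin{cases}2\cdot\frac{3n+1}{3n-3},& n\text{ odd},\\[2pt] 2\cdot\frac{3n+2}{3n-2},& n\text{ even}.\end{cases}
\end{equation*}

\begin{theorem}\label{thm:Main}
Let $n\geq5$ and $1\leq p,q\leq\infty$. The estimate \eqref{eq:Main} holds for all $(\phi,a)$ satisfying $C1)$ and $C2^+)$ if and only if
\begin{equation}\label{eq:Range}
p\geq p_n^*,\qquad \frac np\leq\frac{n-2}{q'},\qquad\text{and, for even $n$,}\quad \frac{6n}{p}+\frac4q\leq3n-2.
\end{equation}
In particular, it holds for $q=p\geq p_n^*$.
\end{theorem}

For $n=6$ the diagonal exponent drops from $18/7$ to $5/2$, which is the critical exponent for the cone itself. For $n=8$ it drops from $12/5$ to $26/11$. When $q=p>p_n^*$ the factor $\lambda^\eps$ can be omitted (Corollary \ref{cor:Removal}). We do not investigate its removal on the boundary of \eqref{eq:Range}.

\medskip

The proof goes through a $2$-broad estimate in the sense of \cite{BG,Guth}. Put $m=n-2$, and write $\bar\omega=\omega'/\omega_{n-1}$ for $\omega=(\omega',\omega_{n-1})\in\R^m\times(0,\infty)$. Fix a real $\zeta\in C_c^\infty((-\frac12,\frac12)^m)$ with $\sum_{k\in\frac12\Z^m}\zeta(\cdot-k)^2=1$. For a constant $K\geq 1$ and $\tau\in\frac1{2K}\Z^m$, let $\beta_\tau(\omega)=\zeta(K(\bar\omega-\tau))^2$. We define
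\begin{equation*}
\Br_Af(x)=\min_{\#\mathcal T\leq A}\ \max_{\tau\notin\mathcal T}|T^\lambda(\beta_\tau f)(x)|.
\end{equation*}
To treat local smoothing at the same time, we use a parameter $\gamma\in\{0,1\}$ and the norms
\begin{equation*}
\|f\|_{(0)}=\|f\|_\infty,\qquad \|f\|_{(1)}=\lambda^{m/2}\|\check f\|_\infty.
\end{equation*}
Write $\pp=\frac12-\frac1p$, $\qq=\frac12-\frac1q$ and $\kappa=m+\gamma$. We call $(p,q)$ \emph{$\gamma$-admissible} if $0<\pp\leq\frac1{n+2}$, $\pp/2\leq\qq\leq\pp$, and
\begin{equation}\label{eq:Admissible}
1+2\gamma\qq\leq\Big(n+1+\frac\kappa2\Big)\pp+\begin{cases}\pp/2,&\kappa\text{ odd},\\ \qq,&\kappa\text{ even}.\end{cases}
\end{equation}

\begin{theorem}\label{thm:Broad}
Let $n\geq5$ and let $(p,q)$ be $\gamma$-admissible. For every $\eps>0$ there is $A=A(\eps,n)$ with the following property. If $T^\lambda$ has a reduced phase and amplitude $1$, and $f\in L^2$ is supported in $\Xi^*=\{\frac15\leq\omega_{n-1}\leq5,\ |\bar\omega|\leq2\}$, then for every $K$
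\begin{equation*}
\|\Br_Af\|_{L^p(B(0,\lambda))}\lesssim_{\eps,K}\lambda^\eps\|f\|_2^{2/q}\|f\|_{(\gamma)}^{1-2/q}+\RD(\lambda)\|f\|_2.
\end{equation*}
\end{theorem}

Reduced phases are defined in Section \ref{subsec:Reductions}. The analytic part of the proof rests on earlier ideas. Induction on scales with a few exceptional balls for each wave packet is due to Wolff \cite{Wolff}. Wang--Wu \cite{WW} combined such a two-ends reduction with refined decoupling \cite{GIOW}. Gan--He--Li--Wu \cite{GHLW} adapted their scheme to cones, introducing a wave packet density and a hairbrush bound for light rays. X.~Wang \cite{WangLS,WangOsc} added a transverse covering $L^2$-estimate. We use these ideas to reduce Theorem \ref{thm:Broad} to counting pairs of light rays which cross transversally.

Our contribution is that count, Theorem \ref{thm:Crossing}. Consider $\delta^{-2j}$ rays forming a $2j$-dimensional family, where $j$ is an integer. After a few short pieces of each ray are deleted, the hairbrush argument shows that an average ray passes transversally within $\delta$ of at most about $\delta^{-j-1/2}$ others. We improve this to $\delta^{-j}$. Nearly parallel rays stay for a short time in null hypersurfaces, where they resemble straight lines. There we project generically to $\R^{j+1}$ and use a high-low decomposition. On the scales where this fails, a localized hairbrush argument applies.

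\medskip

In Section \ref{sec:Smoothing} we apply the case $\gamma=1$ to the wave equation on a compact Riemannian manifold of dimension $d$. Averaging in time is conjectured to gain any number $\sigma<1/p$ of derivatives in $L^p$ for $p_d^*\leq p<\infty$; see \cite{BHS,BHSSurvey}. By examples of Minicozzi--Sogge \cite{MS}, no larger range is possible. The conjecture was proved for $d=2$ in \cite{GLMX} and for odd $d$ in \cite{GHLW}. For even $d\geq4$, the best previous range was $p>2+8/(3d-2-\frac4{d+1})$, due to X.~Wang \cite{WangLS}. Theorem \ref{thm:Smoothing} gives the full range $p\geq2+8/(3d-2)$, so the conjecture holds in all dimensions. A proof of the Euclidean conjecture, whose range is larger, has been announced in \cite{OpenAI}. It is not used here.

\medskip

\emph{Outline of the paper:} Section \ref{sec:Necessary} recalls the necessary conditions. Section \ref{sec:Prelim} sets up reduced phases and wave packets. Section \ref{sec:Entropy} contains counting tools, which are used in Section \ref{sec:Crossing} to prove the crossing estimate. Theorem \ref{thm:Broad} is proved in Section \ref{sec:Induction} and Theorem \ref{thm:Main} in Section \ref{sec:Linear}. Sections \ref{sec:Removal} and \ref{sec:Smoothing} treat $\eps$-removal and local smoothing.

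\medskip

\textbf{Basic Notations:}
\begin{itemize}
\item Points are written $x=(x',x_n)=(x'',x_{n-1},x_n)\in\R^m\times\R\times\R$, and $x_n$ is called time.
\item $\RD(\lambda)$ is a quantity which is $O_N(\lambda^{-N})$ for every $N$.
\item Constants $C$ in exponents depend only on $n$.
\item $\Xi(\theta,s)=\{\omega:\frac14\leq\omega_{n-1}\leq4,\ |\bar\omega-\theta|\leq s\}$.
\end{itemize}

\section{Kakeya compression}\label{sec:Necessary}

The necessity of \eqref{eq:Range} is known; see \cite[Section~1 and Proposition~2.1]{WangOsc}. For completeness we derive it from a small variant of one of the phases in \cite{WangOsc}.

\begin{proposition}\label{prop:Necessary}
Let $n\geq5$. If \eqref{eq:Main} holds for all $(\phi,a)$, then \eqref{eq:Range} holds.
\end{proposition}

\begin{proof}
The second condition comes from the Knapp example for the cone. For the others we may assume $p\geq2$, by interpolation with the trivial $L^\infty$-bound. Write $n=2k+1+l$ with $l\in\{0,1\}$. Split $\omega=(\xi,\eta,\varsigma)$ and $x'=(x_\xi,x_\eta,x_\varsigma)$ according to $\R^k\times\R^k\times\R^l$. For $|x_n|<1$ and $\omega$ near $(e_1,e_2,0)$, let
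\begin{equation*}
\phi(x;\omega)=\langle x',\omega\rangle+h(x_n,\omega),\qquad h(t,\omega)=\sum_{s=2}^4\frac{N_s(\omega)}{s-t},\qquad N_s(\omega)=|(\xi+s\eta,\varsigma)|.
\end{equation*}
The Hessian of $\partial_th$ is positive semidefinite. A vector in its kernel satisfies $(\dot\xi+s\dot\eta,\dot\varsigma)=\mu_s(\xi+s\eta,\varsigma)$ for $s=2,3,4$. Since $\xi$ and $\eta$ are independent, the second difference in $s$ gives $\mu_2=\mu_3=\mu_4$. Thus the kernel is $\R\omega$, and $C1)$, $C2^+)$ hold.

Let $V(\omega)=(0,\sum_s\partial_\xi N_s,0)$. We have $(\partial_\eta-t\partial_\xi)h=\sum_s\partial_\xi N_s$. Hence the curves $t\mapsto(V(\omega)-\partial_\omega h(t,\omega),t)$ lie in $Z_0=\{x_\eta=x_nx_\xi\}$. If $l=1$, those with $\varsigma=0$ lie in $Z_1=Z_0\cap\{x_\varsigma=0\}$.

Let $f_0=\sum_\nu e^{-i\lambda\langle V(\omega_\nu),\cdot\rangle}b_\nu$, where the $b_\nu$ are disjointly supported bumps of height $1$ and radius $\sim\lambda^{-1/2}$, centred at the points $\omega_\nu\in\lambda^{-1/2}\Z^{n-1}$ near $(e_1,e_2,0)$. If $l=1$, let $f_1$ be the part of this sum with $\varsigma_\nu=0$. Take $a=1$ for these frequencies on $\{|x'|\leq C,\ |x_n|\leq1/2\}$. By non-stationary phase, $T^\lambda f_\iota$ is negligible outside the $\lambda^{1/2+\eps}$-neighbourhood of $\lambda Z_\iota$, for $\iota=0,1$. Plancherel's theorem in $x'$ and H\"older's inequality give
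\begin{equation*}
\lambda^{1/2}\|f_\iota\|_2\lesssim\lambda^{(n+\dim Z_\iota)\pp/2+C\eps}\|f_\iota\|_q.
\end{equation*}
Since $\|f_\iota\|_q\sim\lambda^{-\iota/(2q)}$, we get $1\leq(n+\dim Z_\iota)\pp+\iota\qq$. With $\dim Z_0=k+1+l$ and $\dim Z_1=n/2$, these are the first and third conditions.
\end{proof}

\begin{remark}
A preprint version of \cite[Proposition~2.1]{Schippa} asserts that $p\geq p_n$ is necessary, which for even $n\geq6$ would contradict Theorem \ref{thm:Main}. The volume bound there confines $x_{n-1}$ to one interval of length about $\lambda^{1/2}$, but this interval depends on the direction of the wave packet. With the full length $\lambda$, the example gives $p\geq p_n^*$ for even $n$. This is the condition quoted from \cite{Schippa} in \cite{WangOsc}.
\end{remark}

\section{Preliminaries}\label{sec:Prelim}

\subsection{Reductions of the phase and amplitude}\label{subsec:Reductions}

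Write $\phi(x;\omega)=\omega_{n-1}\varphi(x,\bar\omega)$ and $\varphi^\lambda(x,\theta)=\lambda\varphi(x/\lambda,\theta)$. The model is
\begin{equation*}
\varphi_*(x,\theta)=\langle x'',\theta\rangle+x_{n-1}+x_n|\theta|^2/2.
\end{equation*}

\begin{definition}
A smooth function $\varphi:\R^n\times B_m(0,10)\to\R$ has \emph{type $(c,N)$} if all derivatives of $\partial_x\varphi$ and of $\varphi(0,\cdot)$ are bounded and $\|\partial_x(\varphi-\varphi_*)\|_{C^N}\leq c$. Fix small dimensional constants $c_1\ll c_0$. The phase is \emph{reduced} if $\varphi$ has type $(c_0,10)$, and \emph{strongly reduced} if it has type $(c_1,20)$.
\end{definition}

Our constants depend on a reduced phase only through these derivative bounds.

Let $(\phi,a)$ be general, and localize near a point of $\supp a$. After translation and rotations, this point is $x=0$, $\bar\omega=0$, and $G=e_n$ there. By $C1)$ we may use $(\partial_\theta\varphi(x,0),\varphi(x,0),x_n)$ as spatial coordinates. Then $\varphi=\langle x'',\theta\rangle+x_{n-1}+O(|\theta|^2)$, and $C2^+)$ says that $\partial_{x_n}\partial_\theta^2\varphi(0,0)$ is definite. Linear changes of variables make this matrix the identity. Now put
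\begin{equation*}
\varphi_s(x,\theta)=s^{-3}\varphi(s^2x'',s^3x_{n-1},sx_n,s\theta).
\end{equation*}
As $s\to0$, we have $\partial_x\varphi_s\to\partial_x\varphi_*$ in $C^\infty_{loc}$. Fix a small $s$, and multiply $\varphi_s-\varphi_s(0,\cdot)-\varphi_*$ by a cutoff in $x$ which equals $1$ on $B(0,1)$. This produces a strongly reduced phase. All changes of the frequency variable were linear. Finally, a Fourier series in $x$ writes the amplitude as a rapidly convergent sum of terms $e^{i\langle k,x\rangle}a_k(\omega)$.

It therefore suffices to estimate
\begin{equation*}
T^\lambda f(x)=\int e^{i\phi^\lambda(x;\omega)}f(\omega)\,d\omega
\end{equation*}
on $B(0,\lambda)$, for strongly reduced phases and $\supp f\subseteq\Xi(0,1/2)$. Until the end of Section \ref{sec:Linear}, $T^\lambda$ has amplitude $1$ and the phase is at least reduced.

\subsection{Geometric consequences}

The map $\Psi_\theta(x)=(\partial_\theta\varphi(x,\theta),\varphi(x,\theta),x_n)$ is a bi-Lipschitz diffeomorphism of $\R^n$, because its derivative is close to a constant invertible matrix. Define $R_\theta$ by
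\begin{equation}\label{eq:Normal}
\varphi(\Psi_\theta^{-1}(y),\theta+\vartheta)=\langle y'',\vartheta\rangle+y_{n-1}+R_\theta(y,\vartheta).
\end{equation}
Then $R_\theta$ and $\partial_\vartheta R_\theta$ vanish at $\vartheta=0$. If $\varphi$ has type $(c,N)$, then
\begin{equation}\label{eq:Remainder}
\big\|\partial_y\partial_\vartheta^2\big(R_\theta-y_n|\vartheta|^2/2\big)\big\|_{C^{N-3}}\lesssim_{n,N}c.
\end{equation}
Let $\mathsf M(x,\theta)=\partial_{y_n}\partial^2_\vartheta R_\theta(\Psi_\theta(x),0)$. This matrix is Lipschitz in $(x,\theta)$ and close to the identity.

A \emph{ray} with direction $\theta(\ell)=\theta$, $|\theta|\leq4$, is a curve $\ell(t)=\Psi_\theta^{-1}(v,u,t)$, $|t|\leq1$. Fix $C_0\geq2$ such that rays meeting $B(0,2)$ lie in $B(0,C_0)$. By \eqref{eq:Normal} and \eqref{eq:Remainder},
\begin{align}
\tfrac{d}{dt}\varphi(\ell(t),\tilde\theta)&=(\tfrac12+O(c_0))|\tilde\theta-\theta|^2,\label{eq:Causal}\\
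\tfrac{d}{dt}\partial_\theta\varphi(\ell(t),\tilde\theta)&=\mathsf M(\ell(t),\theta)(\tilde\theta-\theta)+O(c_0|\tilde\theta-\theta|^2).\label{eq:Straight}
\end{align}
Let $\tilde\ell$ have direction $\tilde\theta$. Applying these formulas to $\Psi_{\tilde\theta}(\ell(t))-\Psi_{\tilde\theta}(\tilde\ell(t))$ gives
\begin{align}
|\ell(t')-\tilde\ell(t')|&\lesssim|\ell(t)-\tilde\ell(t)|+|\theta-\tilde\theta||t-t'|,\label{eq:Close}\\
|\theta-\tilde\theta||t-t'|&\lesssim|\ell(t)-\tilde\ell(t)|+|\ell(t')-\tilde\ell(t')|.\label{eq:Separate}
\end{align}
For a ball $B=B(z,r)$ with $r\leq\lambda$, the function
\begin{equation}\label{eq:Recentre}
\varphi_B(y,\theta)=r^{-1}\big(\varphi^\lambda(z+ry,\theta)-\varphi^\lambda(z,\theta)\big)
\end{equation}
has the same type as $\varphi$, with uniform derivative bounds.

\subsection{Wave packet decomposition}

Let $B=B(z,r)$ with $|z|\leq2\lambda$ and $1\ll r\leq\lambda$. Let $\mathbb T_B$ be the set of triples $\nu=(\theta,v,u)$ with
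\begin{equation*}
\theta=\theta_\nu\in\tfrac12r^{-1/2}\Z^m,\quad|\theta|\leq4,\quad v\in\partial_\theta\varphi^\lambda(z,\theta)+r^{1/2}\Z^m,\quad u\in\varphi^\lambda(z,\theta)+\Z.
\end{equation*}
Given $\chi\in C_c^\infty((\frac16,6))$ with $0\leq\chi\leq1$, define
\begin{align*}
\mathcal L_\nu(x;\omega)&=(\varphi^\lambda(x,\theta)-u)\omega_{n-1}+\langle\partial_\theta\varphi^\lambda(x,\theta)-v,\omega'-\omega_{n-1}\theta\rangle,\\
d_\nu(x)&=|\varphi^\lambda(x,\theta)-u|+r^{-1/2}|\partial_\theta\varphi^\lambda(x,\theta)-v|,\\
\psi_\nu(\omega)&=(2\pi)^{-\frac{n-1}2}r^{m/4}\chi(\omega_{n-1})\zeta(r^{1/2}(\bar\omega-\theta))e^{i(\mathcal L_\nu(z;\omega)-\phi^\lambda(z;\omega))}.
\end{align*}
Fourier series in the variables $(\omega'-\omega_{n-1}\theta,\omega_{n-1})$ and duality show that
\begin{equation}\label{eq:Bessel}
\sum_\nu|\langle f,\psi_\nu\rangle|^2\leq\|f\|_2^2,\qquad\Big\|\sum_\nu c_\nu\psi_\nu\Big\|_2^2\leq\sum_\nu|c_\nu|^2.
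\end{equation}
Moreover $f=\sum_\nu\langle f,\psi_\nu\rangle\psi_\nu$ if $|\bar\omega|\leq3$ and $\chi(\omega_{n-1})=1$ on $\supp f$.

For $x\in C_0B$, all derivatives of $\varphi^\lambda(x,\cdot)-\varphi^\lambda(z,\cdot)$ are $O(r)$. By Taylor's formula,
\begin{equation}\label{eq:Packet}
e^{i\phi^\lambda(x;\omega)}\psi_\nu(\omega)=r^{m/4}e^{i\mathcal L_\nu(x;\omega)}\,b_{\nu,x}\big(r^{1/2}(\bar\omega-\theta_\nu),\omega_{n-1}\big),
\end{equation}
where $b_{\nu,x}$ ranges over a bounded subset of $C_c^\infty$. Integration by parts gives
\begin{equation}\label{eq:Decay}
|T^\lambda(\beta_\tau\psi_\nu)(x)|\lesssim_{K,N}r^{-m/4}(1+d_\nu(x))^{-N},\qquad x\in C_0B.
\end{equation}

The next definition is a variant of the wave packet density of \cite{GHLW}.

\begin{definition}
For $\Lambda\geq 1$, let $\mathcal D_\Lambda(f,B)$ be the least $\mathcal D$ such that
\begin{equation}\label{eq:Density}
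\sum\big\{|\langle f,\psi_\nu\rangle|^2:\ |\theta_\nu-\theta|\leq s,\ d_\nu\leq\Lambda\text{ somewhere in }B(x,\varrho)\cap C_0B\big\}\leq\mathcal Ds^m\varrho^\gamma
\end{equation}
for all $x$, $\theta$, $r^{-1/2}\leq s\leq1$ and $1\leq\varrho\leq rs$.
\end{definition}

\begin{lemma}\label{lem:Density}
Let $\lambda^\eps\leq\Lambda\leq\lambda$. Up to an additive error $\RD(\lambda)\|f\|_2^2$, the following hold.
\begin{itemize}
\item[(i)] $\mathcal D_\Lambda(f,B(0,\lambda))\lesssim\Lambda^n\|f\|_{(\gamma)}^2$.
\item[(ii)] Let $f'=\sum_{\nu\in\mathbb S}\langle f,\psi_\nu\rangle\psi_\nu$ with $\mathbb S\subseteq\mathbb T_B$, and let $B'$ have centre in $B$ and radius $r'\leq r/2$. Then $\mathcal D_\Lambda(f',B')\lesssim\mathcal D_{C_1\Lambda}(f,B)$ with $C_1=C_1(n)$. Different cutoffs $\chi$ may be used for $B$ and $B'$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) For $\gamma=0$, use \eqref{eq:Bessel} and the fact that the packets in \eqref{eq:Density} are supported in a set of measure $O(s^m)$.

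Let $\gamma=1$. Since the derivatives of $\varphi(0,\cdot)$ are bounded, $\check\psi_\nu$ decays rapidly outside the plate
\begin{equation*}
\{w\in\R^{n-1}:|w_{n-1}+\langle w',\theta_\nu\rangle-u|+\lambda^{-1/2}|w'-v|\leq\Lambda\}.
\end{equation*}
By \eqref{eq:Bessel}, it suffices to show that the plates occurring in \eqref{eq:Density} cover a set of measure $O(\Lambda^n\lambda^ms^m\varrho)$. Put $s_1=(\varrho+\lambda^{1/2})/\lambda$, so that $s_1\leq2s$ and $\lambda s_1^2\leq4\varrho$. Every point $w$ of such a plate satisfies
\begin{equation*}
|w_{n-1}+\langle w',\vartheta\rangle-\varphi^\lambda(x,\vartheta)|\lesssim\Lambda\varrho,\qquad|w'-\partial_\theta\varphi^\lambda(x,\vartheta)|\lesssim\Lambda\lambda s_1
\end{equation*}
for $\vartheta=\theta_\nu$. By Taylor's formula the same holds whenever $|\vartheta-\theta_\nu|\leq s_1$. So the plates lie in $O((s/s_1)^m)$ boxes of measure $O(\Lambda^n\varrho(\lambda s_1)^m)$.

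(ii) Let $\nu'\in\mathbb T_{B'}$ and $d_{\nu'}(y)\leq\Lambda$, where $y\in C_0B'\subseteq C_0B$. We have $\langle\psi_\nu,\psi_{\nu'}\rangle=0$ unless $|\theta_\nu-\theta_{\nu'}|\lesssim(r')^{-1/2}$. In that case apply \eqref{eq:Packet} at $y$ to both packets, and use the variables $(r^{1/2}(\omega'-\omega_{n-1}\theta_\nu),\omega_{n-1})$. The gradient of $\mathcal L_{\nu'}(y;\cdot)$ is $O(\Lambda)$, while that of $\mathcal L_\nu(y;\cdot)$ has size $\sim d_\nu(y)$. Hence $|\langle\psi_\nu,\psi_{\nu'}\rangle|\lesssim_Nd_\nu(y)^{-N}$ if $d_\nu(y)>C_1\Lambda$.

In the sum \eqref{eq:Density} for $(f',B')$, we may therefore keep only those $\nu\in\mathbb S$ with $|\theta_\nu-\theta|\lesssim s$ and $d_\nu\leq C_1\Lambda$ somewhere in $B(x,\varrho)\cap C_0B$. Now apply \eqref{eq:Bessel}.
\end{proof}

\subsection{$L^2$-estimates}

The second estimate below is a version of \cite[Lemma~3.17]{GHLW}.

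\begin{lemma}\label{lem:L2}
Let $f$ be supported in $\{\frac16\leq\omega_{n-1}\leq6,\ |\bar\omega|\leq5\}$. Then $\|T^\lambda f\|_{L^2(B)}^2\lesssim r\|f\|_2^2$. If $|\theta|\leq4$ and $|\bar\omega-\theta|\geq K^{-1}$ on $\supp f$, then for all $u\in\R$ and $\Lambda>0$
\begin{equation*}
\int_{\{x\in B:\,|\varphi^\lambda(x,\theta)-u|\leq\Lambda\}}|T^\lambda f|^2\lesssim_K\Lambda\|f\|_2^2.
\end{equation*}
\end{lemma}

\begin{proof}
By H\"ormander's theorem \cite{Hormander}, $T^\lambda:L^2\to L^2(\lambda S)$ is bounded uniformly in $\lambda$ if $S$ is a compact piece of a hypersurface along which the mixed Hessian of $\phi$ is non-degenerate. The hyperplanes $x_n=\text{const}$ give the first claim.

For the second, use the coordinates \eqref{eq:Normal} and the hypersurfaces $y_{n-1}=\text{const}$. With $\vartheta=\bar\omega-\theta$, the gradient of the phase in $(y'',y_n)$ is $\omega_{n-1}(\vartheta+\partial_{y''}R_\theta,\partial_{y_n}R_\theta)$. By \eqref{eq:Remainder}, its Jacobian in $(\vartheta,\omega_{n-1})$ has modulus $\omega_{n-1}^m(\frac12+O(c_0))|\vartheta|^2\gtrsim K^{-2}$.
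\end{proof}

\subsection{Broad functions}

Call $\tau_1,\tau_2$ \emph{separated} if $|\tau_1-\tau_2|_\infty\geq3/K$, and put $A_0=6^m$. Any $A_0+1$ indices contain a separated pair. Hence, for functions supported in $\{|\bar\omega|\leq5\}$,
\begin{align}
\Br_{A+A'}(f+g)&\leq\Br_Af+\Br_{A'}g,\label{eq:Triangle}\\
\Br_{A_0}f&\leq\max_{\tau_1,\tau_2\text{ separated}}\ \min_{i=1,2}|T^\lambda(\beta_{\tau_i}f)|,\label{eq:BroadBilinear}\\
|T^\lambda f|&\leq A\max_\tau|T^\lambda(\beta_\tau f)|+CK^m\Br_Af.\label{eq:BroadNarrow}
\end{align}

\section{Entropy and a high-low estimate}\label{sec:Entropy}

\subsection{Counting with entropy}

We use the language of uniform sets and branching functions; compare \cite{KS}. Consider a sequence of scales $\delta\to0$ and non-empty finite sets $E=E_\delta$ with $\#E\leq\delta^{-O(1)}$. A \emph{variable} is a sequence of functions on these sets. Its \emph{fibres} are its non-empty level sets. A variable $X$ is \emph{regular}, with \emph{entropy} $H(X)$, if all its fibres have $\delta^{H(X)+o(1)}\#E$ elements, with $o(1)$ uniform over the fibres. To \emph{refine} means to pass to a subsequence and to subsets of relative size $\delta^{o(1)}$.

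\begin{lemma}
Any countable list of variables becomes regular after a refinement. Variables in the list which were already regular keep their entropy.
\end{lemma}

\begin{proof}
Consider first $X_1,\dots,X_J$, and put $M=(1+\log_2\#E)^J$. By pigeonholing, there are $N_1,\dots,N_J$ and at least $\#E/M$ elements whose $X_i$-fibre has size in $[N_i,2N_i)$ for every $i$. Keep these elements. They meet at most $\#E/N_i$ fibres of $X_i$. Repeatedly delete any $X_i$-fibre in which fewer than $N_i/(2JM)$ elements remain. At most $\#E/(2M)$ elements are lost, and the surviving fibres have size between $N_i/(2JM)$ and $2N_i$. Now let $J\to\infty$ so slowly that $JM=\delta^{-o(1)}$, and take a diagonal subsequence along which the exponents converge.
\end{proof}

Whenever variables are introduced, we refine so that all finite tuples of variables named so far are regular. Put $H(X\mid Y)=H(X,Y)-H(Y)$. On \emph{each} fibre of $Y$, the variable $X$ takes $\delta^{-H(X\mid Y)+o(1)}$ values. Consequently
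\begin{equation*}
0\leq H(X\mid Y,Z)\leq H(X\mid Y),\qquad H(X,Z\mid Y)=H(X\mid Y)+H(Z\mid X,Y).
\end{equation*}
We say that $Y$ \emph{determines} $X$ if $H(X\mid Y)=0$. Restricting to a sequence of fibres of $Y$ replaces $H(\cdot)$ by $H(\cdot\mid Y)$.

For a bounded $\R^k$-valued variable $V$ and $s\geq0$, let $[V]_s$ be the dyadic cube containing $V$ with side length in $(\delta^s/2,\delta^s]$. These cubes are nested, so $s\mapsto H([V]_s\mid Y)$ is non-decreasing and $k$-Lipschitz, and it vanishes at $0$. By the same nesting, regularity for rational $s$ implies regularity for all $s$, uniformly on bounded intervals.

\subsection{Straight lines}

The next lemma combines Kaufman's projection argument \cite{Kaufman} with the high-low method of Guth--Solomon--Wang \cite{GSW}. For related results on unions of lines, see \cite{Oberlin,Zahl}.

\begin{lemma}\label{lem:Lines}
Let $1\leq j\leq m$ be an integer, $e,\eta>0$, and $0\leq g_1\leq j<g_1+g_2$. Let $L,Z,\tm$ be variables with $0\leq\tm\leq1$, and let $V,\Omega$ be bounded $\R^m$-valued functions of $L$. Suppose that $(V+\tm\Omega,\tm)$ is constant up to $O(\delta^e)$ on each fibre of $Z$, and that
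\begin{equation*}
H([\Omega]_s\mid Z)\geq g_1s-\eta,\qquad H([\tm]_s\mid L)\geq g_2s-\eta\qquad(0\leq s\leq e).
\end{equation*}
Then $H(L)-H(L\mid Z)\geq j(e-s_0)$, where $s_0=3\eta/(g_1+g_2-j)$.
\end{lemma}

\begin{proof}
We may assume $s_0<e$.

\textbf{Projection:} Among the pairs of elements of $E$ with equal $Z$, the proportion with $|\Omega-\Omega'|\leq\rho$ is at most $\rho^{g_1}\delta^{-\eta-o(1)}$, for $\rho\gtrsim\delta^e$. A random orthogonal projection $\pi:\R^m\to\R^j$ satisfies $|\pi\xi|\leq\rho$ with probability $O((\rho/|\xi|)^j)$. Since $g_1\leq j$, the expected proportion of pairs with $|\pi\Omega-\pi\Omega'|\leq\rho$ obeys the same bound. There are $O(\log\frac1\delta)$ relevant dyadic $\rho$, so one $\pi=\pi_\delta$ works for all of them. Comparing numbers of pairs after refinement gives $H([\pi\Omega]_s\mid Z)\geq g_1s-\eta$.

For $s\leq e$, let $\mathsf T_s=[(\pi V,\pi\Omega)]_s$ and $\mathsf Q_s=[(\pi V+\tm\pi\Omega,\tm)]_s$. As $Z$ determines $\mathsf Q_s$ and $L$ determines $\mathsf T_s$,
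\begin{equation}\label{eq:Rich}
H(\mathsf T_s\mid\mathsf Q_s)+H(\mathsf Q_s\mid\mathsf T_s)\geq(g_1+g_2)s-2\eta\geq js+\eta\qquad(s_0\leq s\leq e).
\end{equation}

\textbf{The high frequencies:} Let $\mu$ be the distribution of $(\pi V,\pi\Omega)$ under normalized counting measure on $E$. For dyadic $\rho\leq 1$, put
\begin{equation*}
F_\rho(y,t)=\rho^{-j}\int e^{-|y-v-tw|^2/\rho^2}\,d\mu(v,w).
\end{equation*}
Let $\mu_\rho$ be the largest measure of a dyadic $\rho$-cube in $\R^{2j}$. We claim that
\begin{equation}\label{eq:High}
\sum_Q\sup_Q|F_\rho-F_{2\rho}|^2\lesssim\rho^{-3j}\mu_\rho,
\end{equation}
where $Q$ runs over the dyadic $\rho$-cubes in $\R^j\times[0,2]$.

The Fourier transform in $y$ of $\rho^{|\alpha|}\partial^\alpha(F_\rho-F_{2\rho})$ is a finite sum of terms $k(\rho\xi)\widehat{\mu'}(\xi,t\xi)$. Here $k$ is Schwartz, $k(0)=0$, and $|\mu'|\lesssim\mu$. Since $\mu$ has bounded support, $|\widehat{\mu'}|^2\lesssim|\widehat{\mu'}|^2*\mathsf w$ for a rapidly decaying weight $\mathsf w$. Integration of $\mathsf w$ in $t$ gains a factor $|\xi|^{-1}$, and $|k(\rho\xi)|^2|\xi|^{-1}\lesssim_N\rho(1+\rho|\xi|)^{-N}$. Thus, for $\varsigma\in\R^{2j}$,
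\begin{equation*}
\int_0^2\!\!\int|k(\rho\xi)|^2\,\mathsf w((\xi,t\xi)-\varsigma)\,d\xi\,dt\lesssim\rho(1+\rho^2|\varsigma|^2)^{-2j}.
\end{equation*}
By Plancherel's theorem, it follows that
\begin{equation*}
\|\rho^{|\alpha|}\partial^\alpha(F_\rho-F_{2\rho})\|_{L^2(\R^j\times[0,2])}^2\lesssim\max_{\mu'}\rho\int\frac{|\widehat{\mu'}(\varsigma)|^2\,d\varsigma}{(1+\rho^2|\varsigma|^2)^{2j}}\lesssim\rho^{1-2j}\mu_\rho.
\end{equation*}
Sobolev's inequality on each $Q$ costs $\rho^{-j-1}$ and gives \eqref{eq:High}.

\textbf{The low frequencies dominate:} Let $\rho=\delta^s$ be dyadic with $s_0\leq s\leq e$, and let $Q$ be a value of $\mathsf Q_s$. There are $\delta^{-H(\mathsf T_s\mid\mathsf Q_s)+o(1)}$ values of $\mathsf T_s$ on its fibre. Each has measure $\delta^{H(\mathsf T_s)+o(1)}$ and consists of lines passing within $O(\rho)$ of $Q$. Hence
\begin{equation*}
\inf_QF_\rho\geq\rho^{-j}\delta^{H(\mathsf T_s)-H(\mathsf T_s\mid\mathsf Q_s)+o(1)}.
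\end{equation*}
Call $Q$ bad if $\sup_Q|F_\rho-F_{2\rho}|\geq\inf_QF_\rho/\log\frac1\delta$. By \eqref{eq:High} and \eqref{eq:Rich}, the proportion of $E$ on which $\mathsf Q_s$ is bad is at most
\begin{equation*}
\delta^{H(\mathsf Q_s)-js-H(\mathsf T_s)+2H(\mathsf T_s\mid\mathsf Q_s)-o(1)}=\delta^{H(\mathsf Q_s\mid\mathsf T_s)+H(\mathsf T_s\mid\mathsf Q_s)-js-o(1)}\leq\delta^{\eta-o(1)}.
\end{equation*}
So some element of $E$ avoids the bad cubes at all these scales. At the corresponding point, $F_{2\rho}\geq(1-1/\log\frac1\delta)F_\rho$ for each of the $O(\log\frac1\delta)$ scales. For the smallest scale $\rho\sim\delta^e$ we obtain $F_\rho\lesssim\delta^{-js_0}$ at this point.

On the other hand, $L$ takes $\delta^{-H(L\mid Z)+o(1)}$ values on the $Z$-fibre of this element. Each has probability $\delta^{H(L)+o(1)}$, and its line passes within $O(\delta^e)$ of the point. Therefore $F_\rho\geq\delta^{-je+H(L)-H(L\mid Z)+o(1)}$ there, and the lemma follows.
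\end{proof}

\section{Transverse crossing estimates}\label{sec:Crossing}

\subsection{Statement and outline of the argument}

Let $\mathbb L_1,\mathbb L_2$ be finite sets of rays in $B(0,C_0)$, with weights $w(\ell)\geq0$. Given $\delta_0$ and $\eps$, the dyadic time intervals with length in $(\delta_0^{\eps^2}/2,\delta_0^{\eps^2}]$ are called \emph{periods}. Suppose that some periods are \emph{marked} on each ray. A pair $(\ell_1,\ell_2)\in\mathbb L_1\times\mathbb L_2$ is a \emph{free $\rho$-crossing} if $|\ell_1(t)-\ell_2(t)|\leq\rho$ at some time $t$ whose period is marked on neither ray. Let $\mathcal I(\rho)$ be the sum of $w(\ell_1)w(\ell_2)$ over the free $\rho$-crossings.

\begin{theorem}\label{thm:Crossing}
Let $2\leq\kappa\leq2m$ be an integer, $0<\eps\leq\frac1{10}$, $\eta>0$ and $K,N\geq1$. Let $\delta_0$ be dyadic and small enough in terms of these parameters and the derivative bounds of $\varphi$. Suppose that directions from $\mathbb L_1$ and from $\mathbb L_2$ differ by at least $K^{-1}$. Suppose also that $\#\mathbb L_i\leq\delta_0^{-N}$, that $w(\mathbb L_i)\leq W\leq D$, and that
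\begin{equation}\label{eq:Ball}
w\big(\{\ell\in\mathbb L_i:\ |\theta(\ell)-\theta|\leq s,\ \ell\cap B(x,s)\neq\emptyset\}\big)\leq Ds^\kappa
\end{equation}
for all $x,\theta$ and $\delta_0\leq s\leq1$. Then one can mark at most $\delta_0^{-\eta}$ periods on each ray so that
\begin{equation}\label{eq:CrossI}
\mathcal I(\delta_0)\leq\delta_0^{-10n\eps}\,W^{3/2}D^{1/2}\delta_0^{(\kappa-1)/2}
\end{equation}
and, if $\kappa$ is even,
\begin{equation}\label{eq:CrossII}
\mathcal I(\delta_0)\leq\delta_0^{-10n\eps}\,WD\,\delta_0^{\kappa/2}.
\end{equation}
\end{theorem}

The bound \eqref{eq:CrossI} is a form of the hairbrush estimate in \cite{GHLW}. The new estimate is \eqref{eq:CrossII}. We mark periods greedily and pass to the scale at which crossings are most abundant. Two functions describe the crossings at this scale: $b$ counts the crossing times along a ray, and $\Gamma$ counts the directions at a crossing point. We shall prove $b(1)+\Gamma(1)\leq\kappa/2+O(\eps)$, which together with \eqref{eq:Ball} gives \eqref{eq:CrossII}.

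\subsection{An extremal configuration}

Further marks only decrease $\mathcal I$, so the two bounds can be treated separately. In \emph{Case I}, let $\mathcal P=\mathcal I(\delta_0)$, and let $\mathcal P_0$ be the right-hand side of \eqref{eq:CrossI}. In \emph{Case II}, write $\kappa=2j$ and let
\begin{equation*}
\mathcal P=\sum_{\rho\geq\delta_0\text{ dyadic}}\rho^{-(j-\eps)}\mathcal I(\rho),\qquad\mathcal P_0=\delta_0^{-9n\eps}WD.
\end{equation*}
It suffices to achieve $\mathcal P\leq\mathcal P_0$. We claim that, whenever $\mathcal P>\mathcal P_0$, marking at most three more periods on each ray decreases $\mathcal P$ by at least $\delta_0^{\eta/2}\mathcal P$. Initially $\mathcal P\lesssim\delta_0^{-\kappa}\mathcal P_0$, so $O(\delta_0^{-\eta/2}\log\frac1{\delta_0})$ applications of the claim prove the theorem.

Suppose that the claim fails for a sequence of marked configurations with $\delta_0\to0$. In Case I put $\delta=\delta_0$. In Case II let $\rho=\delta$ give the largest term in $\mathcal P$, so that
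\begin{equation}\label{eq:Extremal}
\mathcal P\lesssim\delta^{-(j-\eps)}\mathcal I(\delta)\log\tfrac1{\delta_0},\qquad\mathcal I(\rho)\lesssim(\rho/\delta)^{j-\eps}\mathcal I(\delta)\quad(\rho\geq\delta).
\end{equation}
Since $\mathcal I\leq W^2\leq WD$ and $\mathcal P>\mathcal P_0$, in both cases $\delta_0\leq\delta\leq\delta_0^\eps$ and $\mathcal I(\delta)\geq\delta_0^\kappa W^2$.

Rays of weight below $\delta_0^{N+2\kappa}W$ are therefore negligible. By pigeonholing, there are $w_1,w_2$ and a set $E$ of free $\delta$-crossings with $w(\ell_i)\in[w_i,2w_i)$ and
\begin{equation}\label{eq:Pigeon}
w_1w_2\#E=\delta^{o(1)}\mathcal I(\delta).
\end{equation}
On $E$ we consider the two rays $L_1,L_2$ and a choice $\tm$ of an unmarked crossing time. By symmetry we may assume $H([\tm]_1\mid L_2)\leq H([\tm]_1\mid L_1)$. Put
\begin{equation*}
X=[L_1(\tm)]_1,\qquad\Theta=\theta(L_1),\qquad b(t)=H([\tm]_t\mid L_1),\qquad\Gamma(\sigma)=H([\Theta]_\sigma\mid X).
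\end{equation*}

We first note that
\begin{equation}\label{eq:TwoEnds}
b(\eps)>0.
\end{equation}
Otherwise, on each value of $L_1$, a proportion $\delta^{o(1)}$ of its crossings in $E$ occurs in one period, because $\delta^\eps\leq\delta_0^{\eps^2}$. Mark this period and its two neighbours. By \eqref{eq:Separate}, all $\delta$-crossing times of a pair lie within $O(K\delta)$ of each other, so these crossings cease to be free. Then $\mathcal P$ decreases by $\delta_0^{o(1)}\mathcal P$, contrary to our assumption.

Next, count $E$ by choosing $L_2$, $X$, $[\Theta]_1$ and $L_1$ in this order. There are at most $W/w_2$ choices of $L_2$. The pair $(L_2,[\tm]_1)$ determines $X$, so $H(X\mid L_2)\leq b(1)$. By \eqref{eq:Ball}, there are $O(D\delta^\kappa/w_1)$ choices in the last step. Thus
\begin{equation}\label{eq:Count}
\mathcal I(\delta)\leq WD\,\delta^{\kappa-b(1)-\Gamma(1)-o(1)}.
\end{equation}

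\subsection{Three estimates on short tubes}

For $\sigma,t\geq0$ with $\sigma+t\leq1$, let $\tm_*$ be the left endpoint of $[\tm]_t$, and define
\begin{equation*}
Y_{\sigma,t}=\big([\Theta]_\sigma,\ [\tm]_t,\ [L_1(\tm_*)]_{\sigma+t}\big).
\end{equation*}
This is a function of $(L_1,[\tm]_t)$, and it describes a tube of length $\delta^t$ and width $\delta^{\sigma+t}$. By \eqref{eq:Close}, the rays $L_1$ on one fibre stay within $O(\delta^{\sigma+t})$ of each other during $[\tm]_t$. Also by \eqref{eq:Close}, $(X,[\Theta]_\sigma)$ determines $Y_{\sigma,t}$.

In this subsection $\sigma+t+e=1$ with $e>0$, and
\begin{equation*}
Y=Y_{\sigma,t},\qquad Z=Y_{\sigma,t+e},\qquad\mathcal J=H(L_1\mid Y)-H(L_1\mid L_2,Y).
\end{equation*}
The refinement may depend on $(t,e)$, but it does not change $b$ or $\Gamma$.

\begin{lemma}\label{lem:Upper}
In Case II, $\mathcal J\leq(j-\eps)e+2(\eps-t)_+$.
\end{lemma}

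\begin{proof}
Let $Y^+=(Y,[\tm]_\eps)$, so that $H(Y^+\mid Y)\leq(\eps-t)_+$. Consider the triples $(\ell_1,\ell_2,y)$ such that $(\ell_i,y)$ is a value of $(L_i,Y^+)$ for $i=1,2$. Their number is
\begin{equation*}
\delta^{-H(L_1\mid Y^+)-H(L_2,Y^+)+o(1)}\geq\delta^{-\mathcal J+(\eps-t)_++o(1)}\#E.
\end{equation*}
In such a triple, $\ell_2$ crosses some ray of the tube $y$ at a time $t'$, whence $|\ell_1(t')-\ell_2(t')|\lesssim\delta^{1-e}$. The period of $t'$ is specified by $y$, and it is unmarked on both rays. So $(\ell_1,\ell_2)$ is a free $O(\delta^{1-e})$-crossing.

By \eqref{eq:Separate}, the pair fixes $t'$ up to $O(K\delta^{1-e})$, and $1-e\geq t$. Hence it fixes $Y$ up to $O_K(1)$ choices, and it belongs to $O_K(\delta^{-(\eps-t)_+})$ triples. With \eqref{eq:Pigeon} we get $\mathcal I(C\delta^{1-e})\geq\delta^{-\mathcal J+2(\eps-t)_++o(1)}\mathcal I(\delta)$. Compare this with \eqref{eq:Extremal}.
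\end{proof}

Call $t\in[0,1)$ a \emph{point of increase} if $b(t')>b(t)$ for all $t'\in(t,1]$.

\begin{lemma}[Localized hairbrush]\label{lem:Hairbrush}
If $t$ is a point of increase, then $\mathcal J\geq\Gamma(1-t)-\Gamma(1-t-e)$.
\end{lemma}

\begin{proof}
Put $P=(X,[\Theta]_{1-t})$. We first show that
\begin{equation}\label{eq:Disjoint}
H(Z\mid Y)\geq H(P\mid L_2,Y)+b(t+e)-b(t).
\end{equation}
Fix $0<\iota\leq e$ and a value $(\ell_2,y)$ of $(L_2,Y)$. For each value of $P$ on this fibre, choose one crossing $(\ell,\ell_2)$ in the fibre with that value, and let $t'$ be its time.

On the fibre $\{L_1=\ell,\ Y=y\}$, the variable $[\tm]_{t+\iota}$ takes $\delta^{b(t)-b(t+\iota)+o(1)}$ values, and this number tends to infinity. Discard the interval containing $t'$ and its neighbours. The remaining intervals carry $\delta^{b(t)-b(t+e)+o(1)}$ values of $Z$, which we attach to the given value of $P$. It suffices to show that each value $z$ is attached to $O_K(\delta^{-m\iota})$ values of $P$. Then \eqref{eq:Disjoint} follows on letting $\iota\to0$.

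Let $t_z$ be the left endpoint of the time interval of $z$. Suppose that $z$ arises from both $(\ell,t')$ and $(\tilde\ell,t'')$. Then $|\ell(t_z)-\tilde\ell(t_z)|\lesssim\delta$. Assume $t_z<t'\leq t''$, and put $\Phi=\varphi(\cdot,\theta(\tilde\ell))$. By \eqref{eq:Causal}, $\Phi$ is constant along $\tilde\ell$ and non-decreasing along $\ell$. Therefore
\begin{align*}
\Phi(\ell_2(t''))&=\Phi(\tilde\ell(t_z))+O(\delta)=\Phi(\ell(t_z))+O(\delta)\\
&\leq\Phi(\ell(t'))+O(\delta)=\Phi(\ell_2(t'))+O(\delta).
\end{align*}
Along $\ell_2$, however, $\Phi$ increases at a rate $\gtrsim K^{-2}$. Hence $|t'-t''|\lesssim_K\delta$. The same holds, with time reversed, if both times precede $t_z$. In either case $|\ell(t')-\tilde\ell(t')|\lesssim_K\delta$. Since $|t'-t_z|\gtrsim\delta^{t+\iota}$, \eqref{eq:Separate} gives $|\theta(\ell)-\theta(\tilde\ell)|\lesssim_K\delta^{1-t-\iota}$. So there are $O_K(\delta^{-m\iota})$ values of $P$ on each side of $t_z$, and \eqref{eq:Disjoint} is proved.

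Now $H(Z\mid L_1,Y)=b(t+e)-b(t)$, and $(X,[\Theta]_\sigma)$ determines $(Y,Z)$. By \eqref{eq:Disjoint},
\begin{align*}
H(L_1\mid Y)&=H(Z\mid Y)-H(Z\mid L_1,Y)+H(L_1\mid Y,Z)\\
&\geq H(P\mid L_2,Y)+H(L_1\mid X,[\Theta]_\sigma)\\
&=H(P\mid L_2,Y)+H(L_1\mid P)+\Gamma(1-t)-\Gamma(\sigma)\\
&\geq H(L_1\mid L_2,Y)+\Gamma(1-t)-\Gamma(\sigma).\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{lem:HighLow}
In Case II, let $0<t<1$. Suppose that $b'(t)$ and $\Gamma'(1-t)$ exist, that $b'(t)>0$, and that $\Gamma'(1-t)+b'(t)>j$. Then $\mathcal J>(j-\eps)e$ for all sufficiently small $e$.
\end{lemma}

\begin{proof}
Let $e\leq\min(t,\sigma)$. On each fibre of $Y$, fix a value $\theta_0$ of $\Theta$. Put $U=[\varphi(L_1(\tm),\theta_0)]_1$.

By \eqref{eq:Causal}, $\varphi(L_1(\cdot),\theta_0)$ varies by $O(\delta^{t+2\sigma})=O(\delta)$ during $[\tm]_t$. Thus $(L_1,Y)$ determines $U$. On the other hand, $\varphi(L_2(\cdot),\theta_0)$ increases at a rate $\gtrsim K^{-2}$. Thus $(L_2,Y,U)$ determines $X$, and hence $Z$. It follows that
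\begin{align*}
H(L_1\mid Y)&=H(U\mid Y)+H(L_1\mid Y,U),\\
H(L_1\mid L_2,Y)&\leq H(U\mid Y)+H(L_1\mid Z,Y,U),
\end{align*}
and so
\begin{equation}\label{eq:Slab}
\mathcal J\geq H(L_1\mid Y,U)-H(L_1\mid Z,Y,U).
\end{equation}

Restrict to a fibre of $(Y,U)$. On it $\tm_*$ is constant, and we fix a value $x_0$ of $L_1(\tm_*)$. Let $v(x)=\delta^{-\sigma-t}(\partial_\theta\varphi(x,\theta_0)-\partial_\theta\varphi(x_0,\theta_0))$, and put
\begin{equation*}
V=v(L_1(\tm_*)),\qquad\Omega=\delta^{-\sigma}\mathsf M(x_0,\theta_0)(\theta_0-\Theta),\qquad\tilde\tm=\delta^{-t}(\tm-\tm_*).
\end{equation*}
Then $V$ and $\Omega$ are bounded functions of $L_1$, and \eqref{eq:Straight} gives
\begin{equation*}
v(L_1(\tm))=V+\tilde\tm\Omega+O(\delta^t+\delta^\sigma).
\end{equation*}
On a fibre of $Z$, both $v(L_1(\tm))$ and $\tilde\tm$ are constant up to $O(\delta^e)$, again by \eqref{eq:Straight}. So the same is true of $(V+\tilde\tm\Omega,\tilde\tm)$.

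Since $(X,[\Theta]_\sigma)$ determines $(Z,Y,U)$, differentiability gives, uniformly for $0\leq s\leq e$ as $e\to0$,
\begin{align*}
H([\Omega]_s\mid Z,Y,U)&\geq\Gamma(\sigma+s)-\Gamma(\sigma)=\Gamma'(1-t)s+o(e),\\
H([\tilde\tm]_s\mid L_1,Y,U)&=b(t+s)-b(t)=b'(t)s+o(e).
\end{align*}
Apply Lemma \ref{lem:Lines} with $g_1=\min(\Gamma'(1-t),j)$, $g_2=b'(t)$ and an error term of size $o(e)$. It shows that the right-hand side of \eqref{eq:Slab} is at least $je-o(e)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Crossing}}

By \eqref{eq:TwoEnds}, the largest zero $t_0$ of $b$ is a point of increase, and $t_0<\eps$.

\textbf{Case I:} Apply Lemma \ref{lem:Hairbrush} with $t=t_0$ and $\sigma=0$. Here $H(Y)\leq n\eps$, so
\begin{equation*}
\Gamma(1)-m\eps\leq\mathcal J\leq H(L_1)+H(L_2)-H(L_1,L_2)+n\eps.
\end{equation*}
As $L_i$ takes at most $W/w_i$ values, $\mathcal I(\delta)\leq W^2\delta^{\Gamma(1)-2n\eps-o(1)}$. Multiplying by \eqref{eq:Count} and using $b(1)\leq1$, we get $\mathcal I(\delta)^2\leq W^3D\delta^{\kappa-1-2n\eps-o(1)}$. This contradicts $\mathcal P>\mathcal P_0$.

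\textbf{Case II:} Put $g(t)=\Gamma'(1-t)$, and let $\Sigma$ be the closure of the set of points of increase. By Lemmas \ref{lem:Upper} and \ref{lem:Hairbrush} and continuity,
\begin{equation}\label{eq:Gaps}
\int_t^{t'}g\leq j(t'-t)+2(\eps-t)_+\qquad(t\in\Sigma,\ t\leq t'\leq1).
\end{equation}
In particular $g\leq j$ almost everywhere on $\Sigma\cap(\eps,1)$. At almost every point of this set where $b'>0$, Lemmas \ref{lem:Upper} and \ref{lem:HighLow} give $g+b'\leq j$. Hence $g+b'\leq j$ almost everywhere on $\Sigma\cap(\eps,1)$.

Let $t_1=\max(\Sigma\cap[0,\eps])$. On each component of $[t_1,1]\setminus\Sigma$ the function $b$ is constant, and \eqref{eq:Gaps} applies at the left endpoint. At most one of these endpoints is smaller than $\eps$. On $[0,t_1]$ we use $g+b'\leq m+1$. Altogether
\begin{equation*}
\Gamma(1)+b(1)=\int_0^1(g+b')\leq j+(m+3)\eps.
\end{equation*}
Now \eqref{eq:Count} and \eqref{eq:Extremal} give $\mathcal P\leq WD\delta^{-n\eps-o(1)}$. Since $\delta\geq\delta_0$, this contradicts $\mathcal P>\mathcal P_0$. \qed

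\section{Main inductive argument: Proof of the broad estimate}\label{sec:Induction}

Let $0<\eps\leq\frac1{10}$. Implicit constants may depend on $\eps$ and $K$, and $\lambda$ is large in terms of both. For a ball $B$ of radius $r\in[\lambda^{\eps/2},\lambda]$ and $\nu\in\mathbb T_B$, let
\begin{equation*}
P_\nu=\{x\in B:d_\nu(x)\leq r^\eps\},\qquad\mathbb S_B=\{\nu\in\mathbb T_B:P_\nu\neq\emptyset\}.
\end{equation*}
Then $\#\mathbb S_B\leq r^C$. By \eqref{eq:Decay}, the packets outside $\mathbb S_B$ are negligible on $B$.

\subsection{Weighted decoupling}

The following is a weighted form of refined decoupling \cite{GIOW,GHLW}. We derive it from the theorem of Bourgain--Demeter \cite[Theorem~1.2]{BD}. Put $p_0=2n/m$. That theorem states that
\begin{equation*}
\Big\|\sum_iF_i\Big\|_{L^{p_0}(\R^n)}\lesssim_\iota Q^\iota\Big(\sum_i\|F_i\|_{L^{p_0}(\R^n)}^2\Big)^{1/2}\qquad\text{for all }\iota>0,
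\end{equation*}
if the $\hat F_i$ are supported in the $Q^{-2}$-neighbourhoods of boundedly overlapping sectors of aperture $Q^{-1}$ of a truncated light cone.

\begin{lemma}\label{lem:Decoupling}
Let $\mathbb S\subseteq\mathbb S_B$ and $0<\sum_{\nu\in\mathbb S}|c_\nu|^2\leq W$. Put
\begin{equation*}
F=\sum_{\nu\in\mathbb S}c_\nu T^\lambda(\beta_\tau\psi_\nu),\qquad S=r^{-m/2}\sum_{\nu\in\mathbb S}|c_\nu|^2(1+r^{-\eps/2}d_\nu)^{-100n/\eps}.
\end{equation*}
Then $\int_B|F|^{p_0}S^{-2/m}\lesssim r^{1+C\eps}W$.
\end{lemma}

\begin{proof}
Let $Q\sim r^{\eps/6}$ be dyadic. For a dyadic cube $\square\subseteq\R^m$, let $F_\square$, $S_\square$ and $W_\square$ be the parts of $F$, $S$ and $\sum|c_\nu|^2$ with $\theta_\nu\in\square$. We ignore cubes with $W_\square=0$.

Suppose that $\square$ has side $s\in[Q^{10}r^{-1/2},Q^{-10}]$. Let $\square'$ run over its subcubes of side $s/Q$, and fix $\theta\in\square$. Introduce coordinates $y$ by $\lambda\Psi_\theta(x/\lambda)=(s^{-1}y'',y_{n-1},s^{-2}y_n)$, and tile the $y$-space by cubes $U$ of side $Q^3$. By \eqref{eq:Normal}, for $y\in2U$ and $|\vartheta|\lesssim1$,
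\begin{equation*}
\partial_y\varphi^\lambda(x,\theta+s\vartheta)=\big(\vartheta,1,\tfrac12\langle\mathsf M_U\vartheta,\vartheta\rangle\big)+O(Q^{-10}).
\end{equation*}
Here $\mathsf M_U$ is a constant matrix near the identity, and all derivatives of the error obey the same bound.

This has two consequences. First, $d_\nu$ varies by $O(Q^3)$ on $2U$ if $\theta_\nu\in\square$. So each $S_{\square'}$ is comparable to a constant on $2U$. Second, multiply $F_{\square'}$ by a bump supported in $2U$ and equal to $1$ on $U$. Up to an error $\RD(r)W_\square^{1/2}$ in $L^{p_0}$, the product has Fourier support within $Q^{-2}$ of a sector of aperture $O(Q^{-1})$ of the cone over $(\vartheta,1,\frac12\langle\mathsf M_U\vartheta,\vartheta\rangle)$. This cone is a linear image of the light cone.

We decouple, and then apply H\"older's inequality in the form
\begin{equation*}
\Big(\sum a_i^2\Big)^{p_0/2}\Big(\sum S_i\Big)^{-2/m}\leq\sum a_i^{p_0}S_i^{-2/m}.
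\end{equation*}
Since $S_\square\geq r^{-C/\eps}W_\square$ on $2B$, the result for cubes with $2U$ inside $2B$ is
\begin{equation*}
\int_U|F_\square|^{p_0}S_\square^{-2/m}\lesssim Q^\eps\sum_{\square'}\int_{2U}|F_{\square'}|^{p_0}S_{\square'}^{-2/m}+\RD(r)W.
\end{equation*}

To prove the lemma, first split $F$ into cubes of side $Q^{-10}$, at a cost $Q^C$. Then sum the last estimate over $U$ and iterate it until $s<Q^{10}r^{-1/2}$. There are $O(1/\eps)$ steps, and they cost $O(r^\eps)$ in total. Each step enlarges the domain by $O(Q^{-17}r)$, so it stays within $2B$. For the final cubes, \eqref{eq:Decay} and the Cauchy--Schwarz inequality give $|F_\square|^2\lesssim Q^CS_\square$. It remains to note that $\int_{2B}S\lesssim Q^CrW$.
\end{proof}

\subsection{A bilinear estimate}

The next proposition is a form of the transverse covering argument of \cite{WangLS}.

\begin{proposition}\label{prop:Bilinear}
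Let $\tau_1,\tau_2$ be separated, and let $U\subseteq B$ be measurable. For $i=1,2$, let $\mathbb S_i\subseteq\{\nu\in\mathbb S_B:\beta_{\tau_i}\psi_\nu\not\equiv0\}$ and $F_i=\sum_{\nu\in\mathbb S_i}c_\nu T^\lambda(\beta_{\tau_i}\psi_\nu)$, with $\sum_{\mathbb S_i}|c_\nu|^2\leq W$. Put
\begin{equation*}
I=r^{-n}W^2+\sum\big\{|c_{\nu_1}c_{\nu_2}|^2:\ \nu_i\in\mathbb S_i,\ P_{\nu_1}\cap P_{\nu_2}\cap U\neq\emptyset\big\}.
\end{equation*}
Then, for $0\leq\pp\leq\frac1{n+2}$,
\begin{equation*}
\big\|\min(|F_1|,|F_2|)\big\|_{L^p(U)}^2\lesssim r^{1-(n+2)\pp+C\eps}\,W^{1-4\pp}I^{2\pp}.
\end{equation*}
\end{proposition}

\begin{proof}
Let $S_2$ be the weight of Lemma \ref{lem:Decoupling} for $F_2$. On $P_{\nu_2}\cap U$, only those $\nu_1$ for which $P_{\nu_1}$ meets this set contribute to $F_1$, up to rapid decay. Apply the second part of Lemma \ref{lem:L2} to their sum, with $\theta=\theta_{\nu_2}$, and use \eqref{eq:Bessel}. Outside $P_{\nu_2}$, the corresponding term of $S_2$ is at most $r^{-50n}|c_{\nu_2}|^2$. Summing over $\nu_2$ gives
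\begin{equation*}
\int_U|F_1|^2S_2\lesssim r^{\eps-m/2}I.
\end{equation*}
By H\"older's inequality and Lemma \ref{lem:Decoupling},
\begin{equation*}
\int_U\min(|F_1|,|F_2|)^{\frac{2(n+2)}n}\leq\Big(\int_U|F_2|^{p_0}S_2^{-2/m}\Big)^{\frac mn}\Big(\int_U|F_1|^2S_2\Big)^{\frac2n}\lesssim r^{C\eps}W^{\frac mn}I^{\frac2n}.
\end{equation*}
This is the case $\pp=\frac1{n+2}$. The case $\pp=0$ is the first part of Lemma \ref{lem:L2}, and H\"older's inequality gives the rest.
\end{proof}

\subsection{Proof of Theorem \ref{thm:Broad}}

Let $r_0=\lambda$ and $r_{k+1}=r_k^{1-\eps^2/3}$. Let $J=J(\eps)$ be the first index with $r_J\leq\lambda^\eps$, and put $\Lambda_k=C_1^{J-k}\lambda^\eps$. At scale $r_k$ we build wave packets from a cutoff $\chi_k$, where $\chi_0=1$ on $[\frac15,5]$ and $\chi_{k+1}=1$ on $\supp\chi_k$.

We prove by downward induction on $k$ that
\begin{equation}\label{eq:Induction}
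\|\Br_{(J-k)A_0}f\|_{L^p(B)}\lesssim\lambda^{C\eps+\frac{J-k}J\eps}\|f\|_2^{2/q}\mathcal D_{\Lambda_k}(f,B)^\qq+\RD(\lambda)\|f\|_2.
\end{equation}
Here $B$ has radius $r=r_k$ and centre of modulus at most $r_0+\dots+r_{k-1}$. On $\supp f$ we assume $\chi_k(\omega_{n-1})=1$ and $|\bar\omega|\leq2+k/J$. The case $k=0$ and Lemma \ref{lem:Density}(i) give the theorem with $A=JA_0$, after renaming $\eps$.

Write $c_\nu=\langle f,\psi_\nu\rangle$, $\mathcal D=\mathcal D_{\Lambda_k}(f,B)$ and $W=\sum_{\nu\in\mathbb S_B}|c_\nu|^2$. Then $W\leq\|f\|_2^2$, and $W\leq D:=Cr^\gamma\mathcal D$. For $k=J$, \eqref{eq:Induction} follows from these bounds, from $|B|\lesssim\lambda^{n\eps}$, and from the pointwise estimate $\Br_0f\lesssim W^{1/2}+\RD(\lambda)\|f\|_2$ on $B$. Now let $k<J$.

\textbf{Marking the packets:} Rescale $B$ to the unit ball. For $\nu\in\mathbb S_B$, the curve $\{d_\nu=0\}$ becomes a ray $\ell_\nu\subseteq B(0,C_0)$ of the phase \eqref{eq:Recentre}. Give it the weight $|c_\nu|^2$. Choose a dyadic $\delta_0\sim r^{\eps-1/2}$ such that each point of the rescaled $P_\nu$ is within $\delta_0/2$ of the point of $\ell_\nu$ with the same time. Taking $\varrho=rs$ in \eqref{eq:Density} gives \eqref{eq:Ball} with $\kappa=m+\gamma$.

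For each of the $O_K(1)$ relevant separated pairs $\tau_1,\tau_2$, apply Theorem \ref{thm:Crossing} with $\eta=\eps/J$ and $\mathbb L_i=\{\ell_\nu:\beta_{\tau_i}\psi_\nu\not\equiv0\}$. Keep all the resulting marks.

Cover $B$ by $O(r^{C\eps})$ boundedly overlapping balls $B'$ of radius $r_{k+1}$, with centres in $B$. Write $\nu\sim B'$ if $P_\nu$ meets $B'$ at a time which is marked on $\ell_\nu$. In the original coordinates, a period has length at most $r\delta_0^{\eps^2}\leq r_{k+1}$. So each $\nu$ is related to $O(\lambda^{\eps/J})$ balls. With sums over $\mathbb S_B$, put
\begin{equation*}
f_{B'}=\sum_{\nu\sim B'}c_\nu\psi_\nu,\qquad g_{B'}=\sum_{\nu\not\sim B'}c_\nu\psi_\nu.
\end{equation*}
By \eqref{eq:Triangle}, on $B\cap B'$ we have
\begin{equation*}
\Br_{(J-k)A_0}f\leq\Br_{(J-k-1)A_0}f_{B'}+\Br_{A_0}g_{B'}+\RD(\lambda)\|f\|_2.
\end{equation*}

\textbf{The related part:} Apply the induction hypothesis to $f_{B'}$, together with Lemma \ref{lem:Density}(ii). Since $q\leq p$,
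\begin{equation*}
\Big(\sum_{B'}\|f_{B'}\|_2^{2p/q}\Big)^{1/p}\leq\Big(\sum_{B'}\|f_{B'}\|_2^2\Big)^{1/q}\lesssim\lambda^{\eps/J}\|f\|_2^{2/q}.
\end{equation*}
So this part obeys \eqref{eq:Induction}.

\textbf{The unrelated part:} Use \eqref{eq:BroadBilinear} and Proposition \ref{prop:Bilinear} with $U=B\cap B'$. Every pair counted in $I$ is a free $\delta_0$-crossing. Put $\mu=\qq/\pp\in[\frac12,1]$. For odd $\kappa$ we use \eqref{eq:CrossI} and $W\leq D$. For even $\kappa$ we take the geometric mean of \eqref{eq:CrossI} and \eqref{eq:CrossII}, with weights $2-2\mu$ and $2\mu-1$. This gives
\begin{equation*}
I\lesssim r^{C\eps}W^{2-\mu}D^\mu r^{-(\kappa-2+2\mu_*)/4},\qquad\mu_*=\begin{cases}1/2,&\kappa\text{ odd},\\ \mu,&\kappa\text{ even}.\end{cases}
\end{equation*}
Consequently
\begin{equation*}
\|\Br_{A_0}g_{B'}\|_{L^p(B\cap B')}^2\lesssim r^{C\eps}\,r^{1+2\gamma\qq-(n+1+\kappa/2)\pp-\mu_*\pp}\,W^{2/q}\mathcal D^{2\qq}.
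\end{equation*}
The second exponent of $r$ is non-positive by \eqref{eq:Admissible}. Summing over $B'$ completes the induction. \qed

\section{From broad to linear estimates}\label{sec:Linear}

We use the Bourgain--Guth argument \cite{BG}. Write $\mathcal N(f)=\|f\|_2^{2/q}\|f\|_{(\gamma)}^{1-2/q}$.

\begin{proposition}\label{prop:Linear}
Let $n\geq 5$, and let $(p,q)$ be $\gamma$-admissible with $\frac np\leq\frac m{q'}$. If the phase is strongly reduced and $\supp f\subseteq\Xi(0,1/2)$, then
\begin{equation*}
\|T^\lambda f\|_{L^p(B(0,\lambda))}\lesssim_\eps\lambda^\eps\mathcal N(f).
\end{equation*}
\end{proposition}

\begin{proof}
For $s\leq1/2$, let $\mathcal Q(s)$ be the best constant in $\|T^\lambda f\|_{L^p(B(0,\lambda))}\leq\mathcal Q(s)\mathcal N(f)$ among functions supported in some $\Xi(\theta,s)\cap\Xi(0,1/2)$. Let $f$ be such a function, and assume $\tilde\lambda:=\lambda s^2\geq\lambda^\eps$.

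\textbf{Parabolic rescaling:} Put $D_sy=(sy'',s^2y_{n-1},y_n)$. The ball $B(0,\lambda)$ is covered by the images of $B(0,\tilde\lambda)$ under the maps
\begin{equation*}
y\mapsto x=\lambda\Psi_\theta^{-1}\big(D_s(k+y/\tilde\lambda)\big),\qquad k\in n^{-1}\Z^n,\quad|D_sk|\lesssim1.
\end{equation*}
Their Jacobians are $\sim s^{-n}$. By \eqref{eq:Remainder}, the functions
\begin{equation*}
\varphi_k(y,\vartheta)=\langle y'',\vartheta\rangle+y_{n-1}+s^{-2}R_\theta(D_s(k+y),s\vartheta)
\end{equation*}
are reduced, with uniform bounds. Let $T_k^{\tilde\lambda}$ be the associated operators, and put $\tilde f(\omega)=s^mf(s\omega'+\omega_{n-1}\theta,\omega_{n-1})$. By \eqref{eq:Normal},
\begin{equation*}
T^\lambda f(x)=T_k^{\tilde\lambda}\big(e^{i\tilde\lambda\langle k',\cdot\rangle}\tilde f\big)(y).
\end{equation*}
For rescaled functions, $\|\cdot\|_{(\gamma)}$ and $\mathcal N$ are formed with $\tilde\lambda$. Then $\|\tilde f\|_2=s^{m/2}\|f\|_2$, and $\|\tilde f\|_{(\gamma)}=s^m\|f\|_{(\gamma)}$ for both values of $\gamma$.

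Let $g$ be the inverse Fourier transform of $\tilde f$. Choose bumps $h_1,h_2$ such that $h_1=1$ on $\Xi(0,1)$, $\supp h_1\subseteq\Xi^*$, and $h_2=1$ on a large ball. Put
\begin{equation*}
f_k=h_1\cdot\big[h_2(\cdot/\tilde\lambda)\,g(\cdot+\tilde\lambda k')\big]^{\wedge}.
\end{equation*}
The $\omega$-gradient of the phase of $T_k^{\tilde\lambda}$ is $O(\tilde\lambda)$ on $B(0,\tilde\lambda)$. By non-stationary phase, we may replace $e^{i\tilde\lambda\langle k',\cdot\rangle}\tilde f$ by $f_k$, also in the presence of a factor $\beta_\tau$. The error is $\RD(\lambda)\|g\|_\infty$, and $\|g\|_\infty\lesssim\mathcal N(f)$. Moreover,
\begin{equation*}
\sum_k\|f_k\|_2^2\lesssim\|\tilde f\|_2^2,\qquad\|f_k\|_{(\gamma)}\lesssim\|\tilde f\|_{(\gamma)},\qquad\|f_k\|_2\lesssim\tilde\lambda^n\|\tilde f\|_{(\gamma)}.
\end{equation*}
Put $\mathcal N_k=\|f_k\|_2^{2/q}\|\tilde f\|_{(\gamma)}^{1-2/q}$, so that $\mathcal N(f_k)\lesssim\mathcal N_k$ and $\|f_k\|_2\lesssim\tilde\lambda^n\mathcal N_k$. Since $q\leq p$,
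\begin{equation}\label{eq:Sum}
s^{-n/p}\Big(\sum_k\mathcal N_k^p\Big)^{1/p}\lesssim s^{\frac m{q'}-\frac np}\mathcal N(f)\leq\mathcal N(f).
\end{equation}

\textbf{Iteration:} The trivial bound $|T_k^{\tilde\lambda}f_k|\lesssim\|f_k\|_2$ and \eqref{eq:Sum} give
\begin{equation}\label{eq:Trivial}
\mathcal Q(s)\lesssim(\lambda s^2)^{2n}.
\end{equation}
Next let $f_\tau$ be the function whose rescaling is $\beta_\tau\tilde f$. It is supported in a set $\Xi(\theta_\tau,ms/K)$. It is obtained from $f$ by multiplying with a fixed bump composed with a linear map, so $\|f_\tau\|_{(\gamma)}\leq C\|f\|_{(\gamma)}$. Hence $(\sum_\tau\mathcal N(f_\tau)^p)^{1/p}\leq C\mathcal N(f)$, with $C$ independent of $K$.

Apply \eqref{eq:BroadNarrow} in the rescaled variables. Theorem \ref{thm:Broad} and \eqref{eq:Sum} control the broad term, and we obtain
\begin{equation*}
\mathcal Q(s)\leq CA\,\mathcal Q(ms/K)+C_{\eps,K}\lambda^\eps.
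\end{equation*}
Since $A$ does not depend on $K$, we can choose $K$ with $2CA\leq(K/m)^\eps$. Iterate from $s=1/2$ until $\lambda^\eps\leq\lambda s^2\leq K^2\lambda^\eps$, and then use \eqref{eq:Trivial}. The result is $\mathcal Q(1/2)\lesssim\lambda^{C\eps}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Main}]
Necessity is Proposition \ref{prop:Necessary}. The region \eqref{eq:Range} is a convex polygon in the $(1/q,1/p)$-plane. By interpolation, H\"older's inequality in $\omega$ and the trivial case $p=\infty$, it suffices to treat the vertices
\begin{equation*}
(\pp,\qq)=\begin{cases}\big(\frac2{3n+1},\frac{n+1}{(3n+1)(n-2)}\big),&n\text{ odd},\\[4pt]\big(\frac2{3n+2},\frac2{3n+2}\big)\text{ and }\big(\frac{2(n-3)}{n(3n-8)},\frac1{3n-8}\big),&n\text{ even}.\end{cases}
\end{equation*}
For $n\geq5$ these satisfy $\pp\leq\frac1{n+2}$, $\pp/2\leq\qq\leq\pp$ and $n\pp+m\qq\geq1$. The last inequality is $\frac np\leq\frac m{q'}$. For $\gamma=0$ we have $n+1+\kappa/2=3n/2$, and \eqref{eq:Admissible} holds with equality. So Proposition \ref{prop:Linear} applies after the reductions of Section \ref{subsec:Reductions}.

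Normalize $\|f\|_q=1$. The part of $f$ where $|f|\notin[\lambda^{-n},\lambda^n]$ has $L^1$-norm $O(\lambda^{-n})$ and is harmless. The rest splits into $O(\log\lambda)$ pieces $f_i$ with $|f_i|\sim2^i$ on their supports. Each satisfies $\mathcal N(f_i)\lesssim\|f_i\|_q\leq1$, and \eqref{eq:Main} follows.
\end{proof}

\section{$\eps$-removal away from the endpoint}\label{sec:Removal}

\begin{corollary}\label{cor:Removal}
Let $n\geq5$ and $p>p_n^*$. If $(\phi,a)$ satisfies $C1)$ and $C2^+)$, then $\|T^\lambda f\|_{L^p(\R^n)}\lesssim_{\phi,a}\|f\|_p$.
\end{corollary}

\begin{proof}
By \cite[Section~8]{Schippa}, it suffices to prove $\|T^\lambda f\|_{L^p(B)}\lesssim_{\eps,\phi,a}r^\eps\|f\|_p$ for all $p\geq p_n^*$, all amplitudes, and all balls $B=B(z,r)$ with $r\geq 1$. We may assume that $r\leq\lambda$ and that the phase is strongly reduced. Then $T^\lambda f(z+y)=T_B^r(e^{i\phi^\lambda(z;\cdot)}f)(y)$, where $T_B^r$ is built from \eqref{eq:Recentre}. These phases are strongly reduced with uniform bounds. So Section \ref{sec:Linear} applies with $r$ in place of $\lambda$.
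\end{proof}

\section{Sharp local smoothing for Fourier integral operators}\label{sec:Smoothing}

Let $(M,g)$ be a compact Riemannian manifold of dimension $d$, without boundary. Let $u$ solve
\begin{equation*}
\partial_t^2u-\Delta_gu=0,\qquad u(\cdot,0)=f_0,\qquad\partial_tu(\cdot,0)=f_1.
\end{equation*}
Put $\bar s_p=(d-1)(\frac12-\frac1p)$.

\begin{theorem}\label{thm:Smoothing}
Let $d\geq4$, $p_d^*\leq p<\infty$ and $\sigma<1/p$. Then
\begin{equation*}
\|u\|_{L^p(M\times[1,2])}\lesssim_{M,g,p,\sigma}\|f_0\|_{L^p_{\bar s_p-\sigma}(M)}+\|f_1\|_{L^p_{\bar s_p-1-\sigma}(M)}.
\end{equation*}
\end{theorem}

For odd $d$ this is due to \cite{GHLW}. Let $n=d+1$, and consider
\begin{equation*}
\mathcal Fh(x)=\int_{\R^d}e^{i\phi(x;\xi)}a(x;\xi)\hat h(\xi)\,d\xi.
\end{equation*}
Here $a$ is a symbol of order zero, compactly supported in $x\in\R^n$ and vanishing for $|\xi|\leq1$. The phase satisfies $C1)$ and $C2^+)$ on the closed conic hull of $\supp a$. The parametrix construction reduces Theorem \ref{thm:Smoothing} to the following estimate; see \cite[Section~3]{BHS}, \cite{BHSSurvey} or \cite[Section~1.2]{GHLW}.

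\begin{proposition}
Let $d\geq4$, $p_d^*\leq p<\infty$ and $\sigma<1/p$. Then $\|\mathcal Fh\|_{L^p(\R^{d+1})}\lesssim\|h\|_{L^p_{\bar s_p-\sigma}(\R^d)}$.
\end{proposition}

\begin{proof}
Decompose dyadically in frequency, and dilate the piece $|\xi|\sim\lambda$ by $\lambda$. The dilation gains a factor $\lambda^{-1/p}$, and the resulting amplitudes form a bounded subset of $C_c^\infty$. Note that $\bar s_p=m\pp$. By Section \ref{subsec:Reductions}, it suffices to prove
\begin{equation}\label{eq:FIO}
\|T^\lambda(a_0\hat h)\|_{L^p(B(0,\lambda))}\lesssim_\eps\lambda^{m\pp+\eps}\|h\|_p
\end{equation}
for strongly reduced phases and $a_0\in C_c^\infty(\Xi(0,1/2))$, with a constant controlled by finitely many derivatives of $a_0$.

Split $a_0$ into $O(\lambda^{m/2})$ sectors of aperture $\lambda^{-1/2}$, as in \cite{SSS}. For fixed $x$, the kernel of each piece has $L^1$-norm $O(1)$. This gives \eqref{eq:FIO} for $p=\infty$. By interpolation it remains to treat $p=p_d^*$.

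Take $\gamma=1$ and $q=p$, so that $\kappa=d$. Then $\pp=\frac2{3d+1}$ for odd $d$ and $\pp=\frac2{3d+2}$ for even $d$. In both cases \eqref{eq:Admissible} holds with equality. Since $d\geq4$, we also have $\pp\leq\frac1{d+3}=\frac1{n+2}$ and $\frac np\leq\frac m{p'}$. Proposition \ref{prop:Linear} gives
\begin{equation*}
\|T^\lambda(a_0\hat h)\|_{L^p(B(0,\lambda))}\lesssim\lambda^{m\pp+\eps}\|h\|_2^{2/p}\|h\|_\infty^{1-2/p}.
\end{equation*}
Normalize $\|h\|_p=1$. The part where $|h|<\lambda^{-2n}$ is handled by the $L^\infty$-bound. The part where $|h|>\lambda^{2n}$ has $L^1$-norm at most $\lambda^{-2n}$, and the kernel is bounded. Applying the last display to the remaining $O(\log\lambda)$ dyadic level sets of $|h|$ proves \eqref{eq:FIO}.
\end{proof}

\end{document}
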